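\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bgamh}{\partial(\Gamma,\mathcal{H})}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}

\title{Absolutely stable representations of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
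  We prove that the fundamental group of any compact special cube
  complex has a faithful representation into $\GL(n,\Z)$ all of whose
  small deformations in $\GL(n,\R)$ are faithful quasi-isometric
  embeddings. No form of hyperbolicity is assumed, so the theorem
  applies for instance to every right-angled Artin group. The deformed
  representations preserve properly convex domains, and are Anosov on
  hyperbolic quasiconvex subgroups. When the group is relatively
  hyperbolic they are all extended geometrically finite, whatever the
  peripheral subgroups are. This extends, and reproves, the theorem of
  Douba--Fl\'echelles--Weisman--Zhu that cubulated hyperbolic groups
  admit Anosov representations. The main tool is a local-to-global
  principle on CAT(0) cube complexes which requires no dominated
  splitting.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

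A convex cocompact subgroup of a rank-one Lie group remains convex
cocompact when its generators are moved slightly. A basic problem in
higher rank is to find out which discrete groups have a similar
persistence. Adapting a term from \cite{Wei23}, we call a
representation $\rho$ of a finitely generated group $\Gamma$ into a
Lie group $G$ \emph{absolutely stable} if some neighborhood of $\rho$
in $\Hom(\Gamma,G)$ consists of faithful quasi-isometric embeddings.
In higher rank this is much stronger than asking $\rho$ itself to be a
quasi-isometric embedding, as an example of Guichard shows
\cite[Appendix A]{GGKW}.

The main source of stability is the theory of Anosov representations
\cite{Lab06,GW12}. Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ} showed
that it is very widely applicable: every cubulated hyperbolic group has
an Anosov representation. But only hyperbolic groups can have one
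\cite{KLP18,BPS}. Tsouvalas \cite{Tso24,Tso26} has constructed robust
quasi-isometric embeddings of hyperbolic groups which are not Anosov.

Outside the hyperbolic world, the known mechanisms apply to rather
particular groups. Higher-rank lattices are stable because they are
rigid. Reflection groups can be stable because reflections deform only
to reflections \cite{Vin71}, an argument which says nothing about their
torsion-free subgroups. The convex cocompact projective groups of
Danciger--Gu\'eritaud--Kassel \cite{DGK} and the spacelike cocompact
groups of Beyrer--Kassel \cite{BK} are stable because they act
cocompactly on a suitable geometric object. Finally, Weisman
\cite{Wei22} introduced \emph{extended geometrically finite} (EGF)
representations of relatively hyperbolic groups, which persist under
deformations satisfying a condition on the peripheral subgroups. In
\cite{Wei23} he used this theory to look for new absolutely stable
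groups, starting from convex cocompact groups with virtually abelian
peripheral subgroups.

The purpose of this paper is to show that absolute stability is
available for all of the compact special groups of Haglund--Wise
\cite{HW08}.

\subsection{Results}

We say that an infinite group $\Gamma$ is \emph{specially cubulated} by
a CAT(0) cube complex $Y$ if $\Gamma$ acts properly and cocompactly on
$Y$, and some finite-index subgroup acts freely with special quotient.
Any infinite compact special group is specially cubulated. So is any
infinite cubulated hyperbolic group, by Agol's theorem \cite{Ago13}.

\subsubsection{Absolute stability}

Our main result is the following.

\begin{theorem}
  \label{thm:main}
  Let $\Gamma$ be specially cubulated by $Y$. For every sufficiently
  large $n$, there is a representation $\rho:\Gamma\to\GL(n,\Z)$ and a
  neighborhood $\mc W$ of $\rho$ in $\Hom(\Gamma,\GL(n,\R))$ such that
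  every $\rho'\in\mc W$ is faithful, is a quasi-isometric embedding with
  constants independent of $\rho'$, and preserves a properly convex
  domain in $\mathbb P(\R^n)$.
\end{theorem}

The representation $\rho$ is not locally rigid (Remark
\ref{rem:flexible}). If the target is allowed to be disconnected, the
theorem also passes to finite extensions which need not be cubulated.

\begin{cor}
  \label{cor:virtual}
  Every virtually compact special group has an absolutely stable
  representation into a linear semisimple Lie group with finitely many
  components.
\end{cor}

To our knowledge, Theorem \ref{thm:main} is new even for right-angled
Artin groups. It also applies to finite-index subgroups of limit groups
and of finite-volume hyperbolic $3$-manifold groups \cite{Wis21}, and of
the fundamental groups of chargeless graph manifolds and mixed
$3$-manifolds \cite{HP15,Tid}. A closed non-geometric graph manifold
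group is not relatively hyperbolic and has no convex cocompact
projective representation \cite{IZ24}. So these examples lie outside the
scope of both \cite{DGK} and \cite{Wei22}.

\subsubsection{Anosov subgroups}

The representations in $\mc W$ detect the hyperbolic parts of $\Gamma$.
Call a finitely generated subgroup $H<\Gamma$ \emph{narrow} if it is
undistorted and, for some vertex $p$ of $Y$, any two combinatorial
geodesics from $p$ to $hp$ are within a Hausdorff distance bounded
independently of $h\in H$. Subgroups acting cocompactly on a
Gromov-hyperbolic convex subcomplex of $Y$ are narrow. So are the
subgroups which are stable in the sense of Durham--Taylor \cite{DT15}.

\begin{theorem}
  \label{thm:anosov}
  In Theorem \ref{thm:main}, the restriction of every $\rho'\in\mc W$ to
  every narrow subgroup of $\Gamma$ is $1$-Anosov.
\end{theorem}

When $\Gamma$ is hyperbolic it is narrow in itself, so we recover the
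existence theorem of \cite{DFWZ}. Theorem \ref{thm:anosov} is a
consequence of a lower bound on the first singular value gap which holds
for \emph{all} elements of $\Gamma$; see Theorem \ref{thm:local}.

\subsubsection{Extended geometrical finiteness}

For relatively hyperbolic groups, we obtain open sets of EGF
representations with no restriction on the peripheral subgroups.

\begin{theorem}
  \label{thm:egf}
  In Theorem \ref{thm:main}, suppose that $(\Gamma,\mc H)$ is a
  relatively hyperbolic pair. Then every $\rho'\in\mc W$ is $1$-EGF with
  respect to $\mc H$.
\end{theorem}

\subsubsection{Nonlinear deformations}

Part of the argument does not even need the deformation to be linear.
Let $\mathbb S$ be the sphere of rays in $\R^n$.

\begin{theorem}
  \label{thm:c0}
  Let $\rho$ be as in Theorem \ref{thm:main}. Every homomorphism
  $\Gamma\to\Homeo(\mathbb S)$ which is sufficiently $C^0$-close to the
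  action of $\rho$ is injective and has discrete image.
\end{theorem}

\subsection{Methods and earlier work}

As in \cite{DFWZ}, we obtain $\rho$ by mapping $Y$ into the Davis
complex of a right-angled Coxeter group and restricting one of Vinberg's
reflection representations \cite{Vin71}. The authors of \cite{DFWZ}
handle all fully nondegenerate Cartan matrices, whereas we only use
matrices with large entries. The new difficulty is that a deformation of
$\rho$ need not extend to the Coxeter group, and that along geodesics in
a flat there may be no singular value gap. Thus neither the
local-to-global principle of Kapovich--Leeb--Porti \cite{KLP14} nor the
invariant cone criteria of \cite{ABY,BG09,BPS} apply.

We replace these with a cone criterion in which the cone at a vertex is
controlled by \emph{several} of its predecessors at once: each of its
defining inequalities is inherited from a suitably chosen corner of a
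cube. The cubes are the ones appearing in the normal cube paths of
Niblo--Reeves \cite{NR98}. To get singular value gaps from this
criterion we use the classical oscillation argument for positive
operators \cite{Hop63}.

\begin{remark}
  We need cocompactness, so we say nothing about special groups which
  are not virtually compact special. The proof also depends on the
  ordering of $\R$, and we make no claim about deformations in
  $\GL(n,\mathbb C)$.
\end{remark}

\section{Review of Anosov and EGF representations}

Write $\sigma_1(g)\ge\dots\ge\sigma_n(g)$ for the singular values of
$g\in\GL(n,\R)$, and $|\gamma|$ for word length. A representation $\rho$
is a quasi-isometric embedding, even after projecting to
$\mathrm{PGL}(n,\R)$, if
$\log(\sigma_1/\sigma_n)(\rho(\gamma))\ge c|\gamma|-C$ for some $c,C>0$
and all $\gamma$. It is \emph{$1$-Anosov} if such an inequality holds
for $\log(\sigma_1/\sigma_2)$; see \cite{KLP18,BPS} for the equivalence
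with the original definition.

Let $\mc F$ be the space of pairs $([X],[\alpha])$, where $X\in\R^n$ and
$\alpha\in(\R^n)^*$ are nonzero and $\alpha(X)=0$. Two flags
$([X],[\alpha])$ and $([X'],[\alpha'])$ are \emph{transverse} if
$\alpha(X')\neq0$ and $\alpha'(X)\ne0$.

Let $(\Gamma,\mc H)$ be a relatively hyperbolic pair, with Bowditch
boundary $\bgamh$. We take limits of group elements in the
compactification $\Gamma\sqcup\bgamh$. If $\gamma_i\to z_+$ and
$\gamma_i^{-1}\to z_-$, then $\gamma_iz\to z_+$ for every boundary point
$z\ne z_-$.

\begin{definition}[See \cite{Wei22}]
  \label{def:egf}
  A representation $\rho:\Gamma\to\GL(n,\R)$ is \emph{$1$-EGF} if there
  are a closed invariant set $\Lambda\subset\mc F$, a continuous
  equivariant surjection $\phi:\Lambda\to\bgamh$, and open sets
  $C_z\subset\mc F$ for $z\in\bgamh$, with the following properties.
  \begin{enumerate}
  \item Flags in distinct fibers of $\phi$ are transverse.
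  \item If $K\subset\bgamh$ is compact, then $\bigcap_{z\in K}C_z$
    contains a neighborhood of $\phi^{-1}(\bgamh-K)$.
  \item If $\gamma_i^{\pm1}\to z_\pm$, then $\rho(\gamma_i)$ eventually
    maps any compact subset of $C_{z_-}$ into any neighborhood of
    $\phi^{-1}(z_+)$.
  \end{enumerate}
\end{definition}

The version of the definition in \cite{Wei23} only asks for (2) when $K$
is a point. We will verify the stronger version above.

\section{Cube complexes: notation and background}

\subsection{Intervals and the Roller boundary}

Let $Y$ be a locally finite CAT(0) cube complex of dimension $k\ge1$.
Distances $d$, balls $B(y,R)$ and geodesics always refer to the
$1$-skeleton. The \emph{Roller compactification} $\overline Y$ is the
closure of the vertex set $Y^0$ in the compact space of all choices of a
side for each hyperplane. Vertices are isolated in $\overline Y$, and we
write $\partial Y=\overline Y-Y^0$.

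\begin{notation}
  Let $a\in Y^0$ and $b\in\overline Y$, with $d(a,b)=\infty$ if
  $b\in\partial Y$. The \emph{interval} $[a,b]$ is the set of vertices
  $y$ such that every hyperplane separating $a$ from $y$ also separates
  $a$ from $b$. For integers $0\le r\le d(a,b)$, the $r$th \emph{level}
  and the $r$th \emph{layer} of the interval are
  \[
    L_r(a,b)=\{y\in[a,b]:d(a,y)=r\},\qquad
    I_r(a,b)=\{y\in[a,b]:r-k<d(a,y)\le r\}.
  \]
  When $b$ is a vertex, $m_\ell(a,b)$ denotes the number of $r$ for
  which $L_r(a,b)$ has diameter at most $\ell$.
\end{notation}

When $b$ is a vertex, $[a,b]$ is the union of the geodesics from $a$ to
$b$. For fixed $a$ and $r$, the finite sets $L_r(a,b)$ and $I_r(a,b)$
are locally constant in $b$. Every vertex of $I_r(a,b)$ is within
distance $k$ of $L_r(a,b)$.

If $a\neq y$ are vertices, the edges at $y$ whose hyperplanes separate
$y$ from $a$ span a cube, whose vertices lie in $[a,y]$. We call it the
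\emph{descent cube} of $y$ with respect to $a$.

\subsection{Labelings}

Let $S$ be the vertex set of a finite simplicial graph with a
distinguished isolated vertex $*$. Adjacent elements of $S$ are said to
\emph{commute}. For $s\in S$, let $N(s)$ be the set of elements other
than $s$ which do not commute with $s$.

\begin{definition}
  An \emph{$S$-labeling} of $Y$ is a map from the edges of $Y$ to
  $S-\{*\}$ such that:
  \begin{enumerate}
  \item opposite edges of a square have the same label;
  \item distinct edges at a vertex have distinct labels;
  \item two distinct edges at a vertex span a square if and only if
    their labels commute.
  \end{enumerate}
\end{definition}

\begin{lem}
  \label{lem:labels}
  Let $\Gamma$ be specially cubulated by $Y$. For every large $n$ there
  is an $S$-labeling of $Y$ with $|S|=n$, which is equivariant for an
  action of $\Gamma$ on $S$ by graph automorphisms fixing $*$. Each
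  vertex stabilizer of $Y$ acts faithfully on $S$.
\end{lem}
\begin{proof}
  A compact special cube complex has a finite $C$-special cover
  \cite[Proposition 3.10]{HW08}, and further covers remain $C$-special.
  So there is a finite-index normal subgroup $\Gamma'$, acting freely,
  such that $Y/\Gamma'$ has simplicial $1$-skeleton, and its hyperplanes
  do not self-cross, self-osculate (directly or indirectly), or
  inter-osculate. Label each edge by its hyperplane in $Y/\Gamma'$, and
  declare that two labels commute when the hyperplanes cross. This gives
  (1)--(3), and $\Gamma$ acts on the labels. Now add isolated vertices
  to the graph: a copy of the $\Gamma$-set $\Gamma/\Gamma'$, a fixed
  vertex $*$, and any number of further fixed vertices. Vertex
  stabilizers inject into $\Gamma/\Gamma'$, so they act faithfully.
\end{proof}

Fix a labeling. For $\xi\in\overline Y$ and a vertex $y\ne\xi$, let
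$D_\xi(y)$ be the set of labels of the edges at $y$ whose hyperplanes
separate $y$ from $\xi$. We also set
\[
  D_y(y)=\{*\}.
\]
For fixed $y$, the set $D_\xi(y)$ is locally constant in $\xi$. It is
nonempty, and its elements pairwise commute.

\begin{lem}
  \label{lem:descent}
  Let $z\ne y$ be a vertex of the descent cube of $y$ with respect to
  $a$, and let $B\subset D_a(y)$ be the set of labels on a geodesic from
  $z$ to $y$. Then $D_a(z)\cap B=\emptyset$, and every
  $t\in D_a(z)-D_a(y)$ lies in $N(s)$ for some $s\in B$.
\end{lem}
\begin{proof}
  If $z=a$ then $D_a(z)=\{*\}$ and the claim is clear. Otherwise, the
  edges at $z$ with labels in $B$ lead away from $a$, so
  $D_a(z)\cap B=\emptyset$ by (2). Suppose that $t\in D_a(z)$ commutes
  with every element of $B$. By (3) and the flag condition, the edges at
  $z$ with labels in $B\cup\{t\}$ span a cube. This cube contains $y$,
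  and its hyperplane labeled $t$ has $y$ and $z$ on the same side. That
  hyperplane therefore separates $y$ from $a$, so $t\in D_a(y)$.
\end{proof}

\section{A local-to-global principle}
\label{sec:local}

No group appears in this section. We fix an $S$-labeled CAT(0) cube
complex $Y$ of dimension $k$, and set
\[
  n=|S|,\qquad \lambda=32n^4,\qquad \delta=\frac1{2n^3},\qquad
  \eps=\frac1{4n},\qquad \kappa=\frac\delta8 .
\]
Note that $k\le n$. We give $V=\R^S$ the supremum norm $\|\cdot\|$, and
write $e_s$ for the standard basis vectors and $\psi(X)=\sum_sX_s$.

\subsection{Admissible frames}

For $s\in S$, let $\tau_s\in\GL(V)$ be the map which fixes all of the
coordinates except the $s$th, and satisfies
\[
  (\tau_sX)_s=-X_s+\lambda\sum_{u\in N(s)}X_u .
\]
Then $\tau_s^2=1$, and $\tau_s\tau_t=\tau_t\tau_s$ when $s$ and $t$
commute. These are the reflections in Vinberg's representation with all
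nonzero off-diagonal Cartan entries equal to $-\lambda$. If $B$ is a set
of pairwise commuting labels, we write $\tau_B=\prod_{s\in B}\tau_s$.
Since $N(s)\cap B=\emptyset$ for $s\in B$, the map $\tau_B$ applies the
formula above to all of the coordinates in $B$ simultaneously.

\begin{definition}
  A family $(F_y)_{y\in Y^0}$ in $\GL(V)$ is \emph{admissible} if
  \[
    \|F_yF_z^{-1}-\tau_B\|\le\eps
  \]
  whenever $y,z$ are opposite vertices of a cube with label set $B$.
\end{definition}

We think of $F_yX$ as the coordinates of the vector $X$ in a frame at
$y$. Applying the definition to edges, we see that an admissible family
satisfies
\begin{equation}
  \label{eq:lipschitz}
  \|F_yF_z^{-1}\|\le(2n\lambda)^{d(y,z)}\qquad(y,z\in Y^0).
\end{equation}
For $D\subset S$, define a closed convex cone
\[
  U(D)=\{X\in V:\ X_s\ge-\delta\psi(X)\text{ for all }s,\quad
  X_s\le\delta\psi(X)\text{ for all }s\notin D\},
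\]
and define $U'(D)\subset U(D)$ in the same way with $\delta/2$ in place
of $\delta$. Our goal in this section is the following.

\begin{theorem}
  \label{thm:local}
  Let $(F_y)$ be admissible, let $a,b\in Y^0$, and let $T=F_bF_a^{-1}$.
  \begin{enumerate}
  \item $T\,U(\{*\})\subset U(D_a(b))$.
  \item $\psi(Te_*)\ge2^{d(a,b)/k}$.
  \item For every $\ell\ge0$, we have
    \[
      \log\frac{\sigma_1(T)}{\sigma_2(T)}\ge c\,m_\ell(a,b)-C,
    \]
    where $c>0$ depends only on $n,\ell$, and $C$ depends only on $n$.
  \end{enumerate}
\end{theorem}

\subsubsection{Proof strategy}

Consider the square tiling of the plane, with labels $s_1,s_2$
alternating horizontally and $t_1,t_2$ alternating vertically. The
matrix $\tau_{s_1}\tau_{s_2}\tau_{t_1}\tau_{t_2}$ has a top eigenvalue
of multiplicity two. If we only look along one diagonal path, small
errors can slowly rotate the top eigenspace, and no proper cone
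survives.

The squares prevent this. Suppose that we want to bound the horizontal
coordinate of a vector from below at the vertex $(i,j)$. We look at the
vertex $(i,j-1)$, since the vertical step hardly changes this
coordinate. If the horizontal coordinate is the largest one at
$(i,j-1)$, then it is positive, and it stays positive. If not, then the
vertical step magnifies the vector so much that the horizontal
coordinate becomes negligible. The vertical coordinate is handled by
looking at $(i-1,j)$ instead. Lemma \ref{lem:descent} lets us argue in
the same way in any labeled complex.

\subsection{Estimates on cones}

\begin{lem}
  \label{lem:cones}
  Let $D\subset S$.
  \begin{enumerate}
  \item If $X\in U(D)$, then $\|X\|\le2\psi(X)$. If also $X\neq0$, then
    $X_t\ge\psi(X)/n$ for some $t\in D$.
  \item If $X\in U'(D)$ and $\|Z\|\le\kappa\|X\|$, then $X+Z\in U(D)$.
  \end{enumerate}
\end{lem}
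\begin{proof}
  Summing the inequalities $X_s\ge-\delta\psi(X)$ shows that
  $\psi(X)\ge0$. It follows that
  $-\delta\psi(X)\le X_s\le(1+n\delta)\psi(X)$, which gives the norm
  bound. The largest coordinate is at least $\psi(X)/n$. When $X\ne0$
  this exceeds $\delta\psi(X)$, so its index lies in $D$.

  For (2), we have $\|Z\|\le\delta\psi(X)/4$. So
  $\psi(X+Z)\ge(1-n\delta/4)\psi(X)\ge\frac34\psi(X)$, while the bounds
  $\pm\frac\delta2\psi(X)$ on the coordinates of $X$ become bounds
  $\pm\frac{3\delta}4\psi(X)$ on the coordinates of $X+Z$.
\end{proof}

\begin{lem}
  \label{lem:expand}
  Let $B$ be a set of pairwise commuting labels, and let $X\in U(D)$ be
  nonzero. Suppose that $X_t\ge\psi(X)/n$ for some
  $t\in\bigcup_{s\in B}N(s)$, and that $\|X'-\tau_BX\|\le\eps\|X\|$.
  Then
  \[
    \psi(X')\ge12n^3\psi(X),\qquad
    |X'_u|\le\tfrac\delta2\psi(X')\quad\text{for all }u\notin B.
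  \]
\end{lem}
\begin{proof}
  Scale so that $\psi(X)=1$. Then $\|X\|\le2$ and
  $\|X'-\tau_BX\|\le1/(2n)$. We have
  \[
    \psi(\tau_BX)=1-2\sum_{s\in B}X_s
    +\lambda\sum_{s\in B}\sum_{u\in N(s)}X_u .
  \]
  The double sum has at most $n^2$ terms. Each is at least $-\delta$,
  and one is at least $1/n$, so the double sum is at least
  $1/n-n^2\delta=1/(2n)$. Therefore
  \begin{equation}
    \label{eq:expansion}
    \psi(X')\ge\frac{\lambda}{2n}-4n\ge12n^3=\frac6\delta .
  \end{equation}
  For $u\notin B$ we have $|X'_u|\le|X_u|+1/(2n)\le3$, and the second
  claim follows.
\end{proof}

\subsection{Propagation across a cube}

The next proposition is the key step of the paper.

\begin{prop}
  \label{prop:propagate}
  Let $a\ne y$ be vertices, and suppose that a nonzero vector $X(z)$ is
  given for each vertex $z$ of the descent cube of $y$ with respect to
  $a$. Assume that for each such $z\neq y$,
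  \[
    X(z)\in U(D_a(z)),\qquad\|X(y)-\tau_BX(z)\|\le\eps\|X(z)\|,
  \]
  where $B$ is the set of labels on a geodesic from $z$ to $y$. Then
  $X(y)\in U'(D_a(y))$. Moreover, $\psi(X(y))\ge2\psi(X(z))$ when $z$ is
  the vertex opposite to $y$.
\end{prop}
\begin{proof}
  Write $D=D_a(y)$. First let $z$ be the vertex opposite to $y$, so that
  $B=D$. By Lemma \ref{lem:cones}, there is $t\in D_a(z)$ with
  $X(z)_t\ge\psi(X(z))/n$. By Lemma \ref{lem:descent}, $t$ is not in
  $D$, and hence lies in $N(s)$ for some $s\in D$. Lemma
  \ref{lem:expand} now gives $\psi(X(y))\ge2\psi(X(z))>0$ and
  \begin{equation}
    \label{eq:offD}
    |X(y)_u|\le\tfrac\delta2\psi(X(y))\quad\text{for all }u\notin D.
  \end{equation}

  It remains to show that $X(y)_s\ge-\frac\delta2\psi(X(y))$ for each
  $s\in D$. If $D=\{s\}$, then \eqref{eq:offD} forces $X(y)_s>0$.
  Otherwise, let $z$ be the vertex of the descent cube corresponding to
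  $B=D-\{s\}$, and again choose $t\in D_a(z)$ with
  $X(z)_t\ge\psi(X(z))/n$. There are two cases.

  If $t=s$, then since $\tau_B$ fixes the $s$th coordinate,
  \[
    X(y)_s\ge X(z)_s-\eps\|X(z)\|\ge\Big(\frac1n-2\eps\Big)\psi(X(z))>0.
  \]
  If $t\ne s$, then $t\notin D$, because $D_a(z)$ is disjoint from $B$.
  By Lemma \ref{lem:descent}, $t\in N(s')$ for some $s'\in B$. Since
  $s\notin B$, Lemma \ref{lem:expand} gives
  $|X(y)_s|\le\frac\delta2\psi(X(y))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(1) and (2)]
  Let $X\in U(\{*\})$ be nonzero, and set $X(y)=F_yF_a^{-1}X$. Then
  $X(a)\in U(D_a(a))$. By Proposition \ref{prop:propagate} and induction
  on $d(a,y)$, we have $X(y)\in U(D_a(y))$ for every $y$. The vertex
  opposite to $y$ in its descent cube is within distance $k$ of $y$, so
  the same induction gives $\psi(X(y))\ge2^{d(a,y)/k}\psi(X)$.
\end{proof}

\subsection{Singular value gaps}

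Fix an admissible family. For $a\in Y^0$, $b\in\overline Y$ and
$0\le r\le d(a,b)$, consider the closed convex cone
\[
  \mc P_r(a,b)=\{X\in V:F_yX\in U(D_a(y))\text{ for all }y\in I_r(a,b)\}.
\]
In particular $\mc P_0(a,b)=F_a^{-1}U(\{*\})$. For $R\geq0$, let
$\eta(R)=\kappa(2n\lambda)^{-2R}$.

\begin{lem}
  \label{lem:nested}
  The cones $\mc P_r(a,b)$ increase with $r$. Suppose that $r\ge k$ and
  that $I_r(a,b)\subset B(p,R)$ for some vertex $p$. Then
  \[
    X\in\mc P_{r-k}(a,b)\ \text{ and }\ \|F_pZ\|\le\eta(R)\|F_pX\|
    \quad\Longrightarrow\quad X+Z\in\mc P_r(a,b).
  \]
\end{lem}
\begin{proof}
  If $y\in L_{j+1}(a,b)$, then all of the other vertices of its descent
  cube lie in $I_j(a,b)$. So by Proposition \ref{prop:propagate} and
  induction, any $X\in\mc P_j(a,b)$ satisfies $F_yX\in U'(D_a(y))$ for
  all $y\in[a,b]$ with $d(a,y)>j$. This proves the first claim.

  For the second, take $j=r-k$ and $y\in I_r(a,b)$. Then
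  $F_yX\in U'(D_a(y))$, and two applications of \eqref{eq:lipschitz}
  give $\|F_yZ\|\le\kappa\|F_yX\|$. Now apply Lemma \ref{lem:cones}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(3)]
  Write $\mc P_r=\mc P_r(a,b)$ and $X=F_a^{-1}e_*$, and fix $Z\in V$
  with $\|F_aZ\|\le1$. Define
  \[
    \omega_r=\inf\{v-u:\ u,v\in\R,\quad Z-uX\in\mc P_r,\quad
    vX-Z\in\mc P_r\}.
  \]
  For any such $u,v$ we have $(v-u)X\in\mc P_r$, so $v\ge u$. The
  sequence $\omega_r$ is nonincreasing, and $\omega_0\le2/\kappa$ by
  Lemma \ref{lem:cones}(2).

  Suppose that $r\ge k$ and that $L_r(a,b)$ has diameter at most $\ell$.
  Choose $p\in L_r(a,b)$, so that $I_r(a,b)\subset B(p,\ell+n)$, and let
  $\eta=\eta(\ell+n)$. If $Z-uX$ and $vX-Z$ lie in $\mc P_{r-k}$, then
  their sum is $(v-u)X$. So the image under $F_p$ of one of them has
  norm at least $\frac12(v-u)\|F_pX\|$. By Lemma \ref{lem:nested}, we
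  can subtract $\frac\eta2(v-u)X$ from that vector and remain in
  $\mc P_r$. Thus
  \[
    \omega_r\le(1-\eta/2)\,\omega_{r-k}.
  \]
  At least $m_\ell(a,b)/k-1$ of these values of $r$ lie in one residue
  class modulo $k$. Hence $\omega:=\omega_{d(a,b)}$ satisfies
  \[
    \omega\le\frac4\kappa\,(1-\eta/2)^{m_\ell(a,b)/n}.
  \]

  Finally, if $Z-uX$ and $vX-Z$ lie in $\mc P_{d(a,b)}$, then $F_b$ maps
  both of them into $U(D_a(b))$, where $\psi$ is nonnegative. By Lemma
  \ref{lem:cones}(1),
  \[
    \|F_b(Z-uX)\|\le2\psi(F_b(Z-uX))\le2(v-u)\psi(Te_*)
    \le2n(v-u)\|T\|.
  \]
  So $F_bZ=T(F_aZ)$ lies within $2n\omega\|T\|$ of the line $\R\,Te_*$.
  Our bound on $\omega$ is independent of $Z$, and $F_aZ$ is an
  arbitrary vector in the unit ball. It follows that
  $\sigma_2(T)/\sigma_1(T)$ is at most a constant depending only on $n$
  times $(1-\eta/2)^{m_\ell(a,b)/n}$.
\end{proof}

\section{Stability}
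\label{sec:stability}

From now on $\Gamma$ is specially cubulated by $Y$, and we fix a
labeling as in Lemma \ref{lem:labels} and a base vertex $o$. We write
$\Gamma_y$ for the stabilizer of a vertex $y$. Let $P_\gamma$ be the
permutation matrix with $P_\gamma e_s=e_{\gamma s}$. It is an isometry
of $V$, and
\[
  P_\gamma\tau_sP_\gamma^{-1}=\tau_{\gamma s},\qquad
  P_\gamma U(D)=U(\gamma D),\qquad
  \gamma D_\xi(y)=D_{\gamma\xi}(\gamma y).
\]

\subsection{The representation $\rho$}

Since $Y$ is simply connected and the $\tau_s$ satisfy the relations
coming from edges and squares, there is a unique family $(E_y)$ in
$\GL(n,\Z)$ with $E_o=1$ and $E_y=\tau_sE_z$ whenever $y,z$ are joined
by an edge labeled $s$. For $\gamma\in\Gamma$, the matrix
$E_{\gamma y}^{-1}P_\gamma E_y$ does not change when $y$ crosses an
edge, so it is independent of $y$. We call it $\rho(\gamma)$. The
identity
\[
  E_{\gamma y}\,\rho(\gamma)=P_\gamma E_y
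\]
shows that $\rho:\Gamma\to\GL(n,\Z)$ is a homomorphism, and that
$\rho(\gamma)=P_\gamma$ for $\gamma\in\Gamma_o$.

\begin{prop}
  \label{prop:frames}
  There is a neighborhood $\mc W$ of $\rho$ in $\Hom(\Gamma,\GL(V))$
  such that each $\rho'\in\mc W$ is injective on $\Gamma_o$, and has an
  admissible family $(F_y)$ satisfying $\|F_o^{\pm1}\|\le2$ and
  \begin{equation}
    \label{eq:equivariant}
    F_{\gamma y}\,\rho'(\gamma)=P_\gamma F_y
    \qquad(\gamma\in\Gamma,\ y\in Y^0).
  \end{equation}
\end{prop}
\begin{proof}
  Choose a finite set $Y_0\ni o$ of representatives for the orbits of
  vertices. For $y\in Y_0$, set
  \[
    F_y=\frac1{|\Gamma_y|}\sum_{g\in\Gamma_y}P_g^{-1}E_y\,\rho'(g).
  \]
  This is continuous in $\rho'$ and equals $E_y$ when $\rho'=\rho$, so
  it is invertible for $\rho'$ near $\rho$. It satisfies
  $F_y\rho'(g)=P_gF_y$ for $g\in\Gamma_y$. So the formula
  $F_{\gamma y}=P_\gamma F_y\rho'(\gamma)^{-1}$ extends it to a
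  well-defined family satisfying \eqref{eq:equivariant}.

  If $y,z$ are opposite vertices of a cube with label set $B$, then the
  number $\|F_yF_z^{-1}-\tau_B\|$ only depends on the $\Gamma$-orbit of
  $(y,z)$. It is continuous in $\rho'$ and vanishes at $\rho$. There are
  finitely many such orbits, so the family is admissible for $\rho'$
  near $\rho$. The remaining conditions hold on a neighborhood of $\rho$
  since $E_o=1$ and $\rho$ is injective on the finite group $\Gamma_o$.
\end{proof}

\subsection{Linear deformations}

Let $\rho'\in\mc W$. For every vertex $p$, \eqref{eq:equivariant} gives
\begin{equation}
  \label{eq:compare}
  \rho'(\gamma)=F_p^{-1}\big(F_pF_{\gamma p}^{-1}\big)P_\gamma F_p .
\end{equation}
So the singular values of $\rho'(\gamma)$ agree with those of
$F_pF_{\gamma p}^{-1}$ up to a factor independent of $\gamma$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
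  By Theorem \ref{thm:local}(2) and \eqref{eq:compare},
  \[
    \|\rho'(\gamma)\|\ge\frac1{4n}\,2^{d(o,\gamma o)/k}.
  \]
  Applying this to $\gamma$ and $\gamma^{-1}$ shows that $\rho'$ is a
  quasi-isometric embedding. The constants are uniform in $\rho'$, by
  this inequality and by \eqref{eq:lipschitz}.

  If $\rho'(\gamma)=1$, then $F_{\gamma o}F_o^{-1}e_*=P_\gamma e_*=e_*$,
  so $\gamma o=o$ by Theorem \ref{thm:local}(2). As $\rho'$ is injective
  on $\Gamma_o$, it is faithful.

  The cones $F_a^{-1}U(\{*\})$, for $a\in Y^0$, have nonempty interior
  by Lemma \ref{lem:cones}(2), and they are permuted by $\rho'(\Gamma)$.
  By Theorem \ref{thm:local}(1) they all lie in $F_o^{-1}U(S)$, which is
  a closed convex cone containing no line. So the interior of their
  convex hull projects to an invariant properly convex domain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
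  Let $H$ be narrow, with vertex $p$. If two geodesics with the same
  endpoints are within Hausdorff distance $R$, then their points at any
  given level are within distance $2R$. So there is $\ell$ such that
  $m_\ell(hp,p)=d(hp,p)+1$ for all $h\in H$. Since $H$ is undistorted,
  the result follows from Theorem \ref{thm:local}(3) and
  \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:virtual}]
  Let $\Delta$ be virtually compact special; we may assume that it is
  infinite. Choose a compact special normal subgroup $\Gamma$ with
  finite quotient $Q$, and let $\rho$ be the representation of $\Gamma$
  constructed above. Inducing $\rho$ gives a homomorphism from $\Delta$
  to $G=\SL^\pm(n,\R)^Q\rtimes Q$. Its projection to $Q$ is the quotient
  map, and one coordinate of its restriction to $\Gamma$ is $\rho$. Any
  nearby homomorphism has the same projection to $Q$, and the
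  corresponding coordinate of its restriction to $\Gamma$ lies in
  $\mc W$. So it is a faithful quasi-isometric embedding.
\end{proof}

\begin{remark}
  \label{rem:flexible}
  Section \ref{sec:local} and the construction of $\rho$ work for any
  real $\lambda\ge32n^4$, giving a family $\rho_\lambda$ which is
  polynomial in $\lambda$. Let $\gamma$ have infinite order, so that
  $d(o,\gamma^io)$ grows linearly. By \eqref{eq:expansion}, the spectral
  radius of $\rho_\lambda(\gamma)$ tends to infinity with $\lambda$. So
  some coefficient of its characteristic polynomial is a nonconstant
  polynomial in $\lambda$, and $\rho$ is not locally rigid.
\end{remark}

\subsection{Nonlinear deformations}

\begin{proof}[Proof of Theorem \ref{thm:c0}]
  Let $O\subset\mathbb S$ be the set of rays in the interior of
  $U(\{*\})$. We claim that if $\rho':\Gamma\to\Homeo(\mathbb S)$ is
  close to $\rho$, then $\rho'(\gamma)^{-1}O$ is disjoint from $O$ for
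  all $\gamma\notin\Gamma_o$. This implies the theorem, since $O$ is
  open and nonempty, and $\rho'$ is injective on the finite group
  $\Gamma_o$.

  Fix $x\in O$ and $\gamma\notin\Gamma_o$, and let $Y_0\ni o$ be a set
  of representatives for the orbits of vertices. For each vertex $y$,
  write $y=\gamma_y\bar y$ with $\bar y\in Y_0$, taking $\gamma_o=1$ and
  $\gamma_{\gamma o}=\gamma$. Let $x_y=\rho'(\gamma_y)^{-1}x$, and let
  $X(y)$ be a vector on the ray
  $E_y\rho(\gamma_y)x_y=P_{\gamma_y}E_{\bar y}\,x_y$.

  Suppose that $y,z$ are opposite vertices of a cube with label set $B$.
  The element $g=\gamma_y^{-1}\gamma_z$ satisfies
  $d(\bar y,g\bar z)\le k$, so it lies in a finite set independent of
  all of our choices. The vectors $X(y)$ and $\tau_BX(z)$ lie on the
  rays
  \[
    P_{\gamma_y}E_{\bar y}\,\rho'(g)x_z\qquad\text{and}\qquad
    P_{\gamma_y}E_{\bar y}\,\rho(g)x_z .
  \]
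  If $\rho'$ is close enough to $\rho$, the unit vectors on these rays
  are within $\eps/(2n\lambda)$ of each other, uniformly in all choices.
  Since $\|\tau_B\|\le2n\lambda$, after multiplying $X(z)$ by a positive
  scalar we get $\|X(y)-\tau_BX(z)\|\le\eps\|X(z)\|$.

  Such rescalings preserve our cones. So Proposition
  \ref{prop:propagate} and induction show that $X(y)\in U(D_o(y))$ for
  all $y$. Taking $y=\gamma o$, we find that the ray
  $\rho'(\gamma)^{-1}x$ lies in a cone $U(D)$ with $*\notin D$. By Lemma
  \ref{lem:cones}(1), such a cone meets $U(\{*\})$ only at the origin.
\end{proof}

\section{Extended geometrical finiteness}

In this section we prove Theorem \ref{thm:egf}. Fix a relatively
hyperbolic pair $(\Gamma,\mc H)$, a representation $\rho'\in\mc W$, and
a family $(F_y)$ as in Proposition \ref{prop:frames}. We write
$\gamma X$ and $\gamma\alpha$ for the actions of $\rho'(\gamma)$ on $V$
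and $V^*$. We use the norm $|X|=\|F_oX\|$ on $V$ and the dual norm on
$V^*$.

\subsection{Bottlenecks}

We only need one fact about relative hyperbolicity. It comes from the
attractor sum theorem and the generalized Karlsson lemma of Gerasimov.

\begin{fact}[See \cite{Ger12}]
  \label{fact:karlsson}
  The set $\hat Y=Y^0\sqcup\bgamh$ has a $\Gamma$-invariant compact
  metrizable topology in which the vertices are isolated and dense. If
  $\gamma_i\to z\in\bgamh$, then $\gamma_iy\to z$ for every vertex $y$.
  If $A,A'\subset\hat Y$ have disjoint closures, then there is $R_0$
  such that every geodesic from a vertex of $A$ to a vertex of $A'$
  meets $B(o,R_0)$.
\end{fact}

Suppose that two sequences of vertices $y_i,y_i'$ converge to the same
point $\xi\in\partial Y$. Any fixed vertex is separated from $\xi$ by a
hyperplane, and therefore lies outside of $[y_i,y_i']$ for large $i$. By
Fact \ref{fact:karlsson}, the two sequences cannot have distinct limits
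in $\hat Y$. So the identity map on $Y^0$ extends to a continuous
equivariant map
\[
  \pi:\overline Y\to\hat Y,
\]
which by compactness takes $\partial Y$ onto $\bgamh$.

\begin{lem}
  \label{lem:bottleneck}
  Let $A,A'\subset\hat Y$ be open sets with disjoint closures. There is
  $R$ such that, for every vertex $a\in A$ and every
  $b\in\pi^{-1}(A')$, there is an integer $0\le r\le d(a,b)$ with
  \[
    |r-d(a,o)|\le R,\qquad I_r(a,b)\subset B(o,R).
  \]
\end{lem}
\begin{proof}
  First suppose that $b$ is a vertex. Choose $p\in[a,b]\cap B(o,R_0)$
  and let $r=d(a,p)$. Any $y\in L_r(a,b)$ lies on a geodesic from $a$ to
  $b$, and this geodesic contains some $q\in B(o,R_0)$. Then
  $d(y,q)=|d(a,p)-d(a,q)|\le2R_0$. So $L_r(a,b)\subset B(o,3R_0)$, and
  we can take $R=3R_0+k$.

  If $b\in\partial Y$, approximate it by vertices $b_j\in A'$. The
  corresponding values of $r$ are bounded, so we may assume that they
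  are constant. Then $I_r(a,b_j)=I_r(a,b)$ for large $j$.
\end{proof}

\subsection{Defining the boundary set}

For $\xi\in\partial Y$, define
\begin{align*}
  \mc C(\xi)&=\{X\in V:F_yX\in U(D_\xi(y))\text{ for all }y\in Y^0\},\\
  \mc C^*(\xi)&=\{\alpha\in V^*:\alpha\ge0\text{ on }\mc P_r(a,\xi)
                \text{ for all }a\in Y^0,\ r\ge0\}.
\end{align*}
Both families of cones are equivariant. They also have closed graphs
over $\partial Y$, because each of the sets $D_\xi(y)$ and
$\mc P_r(a,\xi)$ is locally constant in $\xi$. Applying Proposition
\ref{prop:propagate} with a vertex $a$ very close to $\xi$, we see that
\begin{equation}
  \label{eq:slack}
  F_yX\in U'(D_\xi(y))\qquad\text{for all }X\in\mc C(\xi),\ y\in Y^0.
\end{equation}

\begin{lem}
  \label{lem:nonempty}
  For each $\xi\in\partial Y$ there are nonzero $X\in\mc C(\xi)$ and
  $\alpha\in\mc C^*(\xi)$ with $\alpha(X)=0$.
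\end{lem}
\begin{proof}
  Choose vertices $b_i\to\xi$, and set $X_i=F_{b_i}^{-1}e_*$ and
  $\alpha_i=\psi\circ F_{b_i}$. After passing to a subsequence,
  $X_i/|X_i|\to X$ and $\alpha_i/|\alpha_i|\to\alpha$. Theorem
  \ref{thm:local}(1) gives $F_yX_i\in U(D_{b_i}(y))$ for all $y$, so
  $X\in\mc C(\xi)$. For fixed $a,r$ and large $i$, we have
  \[
    \mc P_r(a,\xi)=\mc P_r(a,b_i)\subset\mc P_{d(a,b_i)}(a,b_i),
  \]
  and $\alpha_i$ is nonnegative on the last cone. So
  $\alpha\in\mc C^*(\xi)$.

  By Theorem \ref{thm:local}(2), we have $|X_i|\to\infty$ and
  $|\alpha_i|\ge\alpha_i(F_o^{-1}e_*)\ge1$. Since $\alpha_i(X_i)=1$, we
  conclude that $\alpha(X)=0$.
\end{proof}

\begin{lem}
  \label{lem:transverse}
  If $\pi(\xi)\ne\pi(\zeta)$, then $\alpha(X)>0$ for all nonzero
  $X\in\mc C(\xi)$ and $\alpha\in\mc C^*(\zeta)$.
\end{lem}
\begin{proof}
  Apply Lemma \ref{lem:bottleneck} to neighborhoods $A$ of $\pi(\xi)$
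  and $A'$ of $\pi(\zeta)$. Choose a vertex $a\in A$ so close to $\xi$
  that $D_a=D_\xi$ on $B(o,R)$, and choose $r$ with
  $I_r(a,\zeta)\subset B(o,R)$. By \eqref{eq:slack} and Lemma
  \ref{lem:cones}(2), $X$ lies in the interior of $\mc P_r(a,\zeta)$.
  The nonzero functional $\alpha$ is nonnegative on this cone, so it is
  positive at $X$.
\end{proof}

For $z\in\bgamh$, let $\Lambda_z$ be the set of flags
$([X],[\alpha])\in\mc F$ such that $X\in\mc C(\xi)$ and
$\alpha\in\mc C^*(\zeta)$ for some $\xi,\zeta\in\pi^{-1}(z)$. These sets
are nonempty by Lemma \ref{lem:nonempty}. By Lemma \ref{lem:transverse}
they are pairwise transverse, and in particular disjoint. So there is an
equivariant surjection
\[
  \phi:\Lambda=\bigcup_z\Lambda_z\to\bgamh,\qquad\phi^{-1}(z)=\Lambda_z.
\]
Since $\partial Y$ is compact, $\pi$ is continuous, and our cones have
closed graphs, the graph of $\phi$ is compact. Therefore $\Lambda$ is
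compact and $\phi$ is continuous.

\subsection{Dynamics on flags}

For $z\in\bgamh$, call an open set $\mc O\subset\mc F$ a \emph{$z$-basin}
if, whenever $\gamma_i\to z_+$, $\gamma_i^{-1}\to z$ and $f_i\in\mc O$,
every accumulation point of $\gamma_if_i$ lies in $\Lambda_{z_+}$.

\begin{prop}
  \label{prop:basin}
  Let $K\subset\bgamh$ be compact. Every flag in $\phi^{-1}(\bgamh-K)$
  has a neighborhood which is a $z$-basin for all $z\in K$.
\end{prop}
\begin{proof}
  Write the flag as $([X_0],[\alpha_0])$, with $X_0\in\mc C(\xi)$,
  $\alpha_0\in\mc C^*(\zeta)$ and $\pi(\xi)=\pi(\zeta)\notin K$. Choose
  open sets $A\supset K$ and $A'\ni\pi(\xi)$ in $\hat Y$ with disjoint
  closures. Choose $R$ so that Lemma \ref{lem:bottleneck} holds for both
  $(A,A')$ and $(A',A)$, and let $\eta=\eta(R)$. Consider the open sets
  \begin{align*}
    O&=\{X\in V:F_yX\in\operatorname{int}U(D_\xi(y))
       \text{ for all }y\in B(o,R)\},\\
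    O^*&=\{\alpha\in V^*:|\alpha-\alpha_0|<\eta|\alpha_0|\}.
  \end{align*}
  The first contains $X_0$ by \eqref{eq:slack}. We show that the set of
  flags $([X],[\alpha])$ with $X\in O$ and $\alpha\in O^*$ is the
  required neighborhood.

  Let $\gamma_i\to z_+$ and $\gamma_i^{-1}\to z\in K$, and let
  $X_i\in O$ and $\alpha_i\in O^*$ satisfy $\alpha_i(X_i)=0$. Given any
  subsequence, we may pass to a further one so that
  \[
    \gamma_i\xi\to\xi',\qquad\gamma_i\zeta\to\zeta',\qquad
    \frac{\gamma_iX_i}{|\gamma_iX_i|}\to X',\qquad
    \frac{\gamma_i\alpha_i}{|\gamma_i\alpha_i|}\to\alpha'.
  \]
  Then $\alpha'(X')=0$. Also $\pi(\xi')=\pi(\zeta')=z_+$, since
  $\pi(\xi)\ne z$. It remains to check that $X'\in\mc C(\xi')$ and
  $\alpha'\in\mc C^*(\zeta')$.

  Fix a vertex $y$. For large $i$, the vertex $y_i=\gamma_i^{-1}y$ lies
  in $A$. Choose a vertex $a_i\in A'$ so close to $\xi$ that
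  $D_{a_i}=D_\xi$ on $B(o,R)\cup\{y_i\}$. Some layer $I_r(a_i,y_i)$ lies
  in $B(o,R)$, so $X_i\in\mc P_r(a_i,y_i)$. Since these cones increase
  with $r$, we get $F_{y_i}X_i\in U(D_\xi(y_i))$. By equivariance,
  \[
    F_y\gamma_iX_i\in U(D_{\gamma_i\xi}(y))=U(D_{\xi'}(y))
  \]
  for large $i$. Thus $X'\in\mc C(\xi')$.

  Now fix a vertex $a$ and $r\ge0$, and this time set
  $a_i=\gamma_i^{-1}a$. For large $i$ we have $a_i\in A$, so
  $I_{r_i}(a_i,\zeta)\subset B(o,R)$ for some
  $r_i\ge d(a_i,o)-R\ge r+k$. Let $X\in\mc P_r(a_i,\zeta)$. By Lemma
  \ref{lem:nested}, the ball of radius $\eta|X|$ about $X$ lies in
  $\mc P_{r_i}(a_i,\zeta)$. Since $\alpha_0$ is nonnegative there,
  $\alpha_0(X)\ge\eta|\alpha_0||X|$, and hence $\alpha_i(X)\ge0$. By
  equivariance, $\gamma_i\alpha_i$ is nonnegative on
  $\mc P_r(a,\gamma_i\zeta)$, which equals $\mc P_r(a,\zeta')$ for large
  $i$. Thus $\alpha'\in\mc C^*(\zeta')$.
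\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:egf}]
  We have already seen that $\phi$ is a continuous equivariant
  surjection from a compact invariant set, and that it satisfies
  condition (1) of Definition \ref{def:egf}. Let $C_z$ be the union of
  all of the $z$-basins. Condition (2) is Proposition \ref{prop:basin}.
  Any compact subset of $C_{z_-}$ is covered by finitely many
  $z_-$-basins. So if $\gamma_i^{\pm1}\to z_\pm$, its images under
  $\gamma_i$ accumulate only on $\phi^{-1}(z_+)$, which is condition
  (3).
\end{proof}

\end{document}
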